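\documentclass[11pt]{article}

\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\Batch}{\mathrm{Batch}}
\newcommand{\word}{\mathrm{word}}
\newcommand{\merge}{\mathrm{merge}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}

\title{Merlin--Arthur Refutations of 4-SUM \\ in Almost Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

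\begin{abstract}
We study how quickly a single message from an untrusted prover can convince a randomized verifier that an instance of $k$-SUM or Subset Sum has no solution.

Our main result is a Merlin--Arthur (MA) protocol that refutes 4-SUM on lists of length $N$ in time $N^{1+o(1)}$. This is optimal up to the $o(1)$ term, and improves on the $\tilde O(N^{4/3})$ bound of Akmal, Chen, Jin, Raj, and Williams (ITCS 2022). It lowers the MA time for refuting Subset Sum on $n$ numbers from $2^{n/3}\poly(n)$ to $2^{n/4+o(n)}$, a full quadratic speedup over meet-in-the-middle. We also lower the MA time for quantified Boolean formulas from $2^{4n/5}\poly(n)$ to $2^{2n/3}\poly(n)$, and to $2^{n/2+o(n)}$ when there are $o(n/\log n)$ alternations. All results are unconditional.

The 4-SUM protocol replaces the single large prime of earlier protocols with many small primes, following the communication protocols of Chen (Theory of Computing, 2020) and of Abboud and Ron-Zewi (2023). This yields a hash table of low algebraic degree, which we verify with the batch evaluation method of Williams (CCC 2016).
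\end{abstract}

\section{Introduction}\label{sec:intro}

When a search problem has a solution, the solution itself is a short proof of this fact. It is much less clear how to prove that no solution exists. Classical complexity theory asks whether such \emph{refutations} can always be checked in polynomial time. Fine-grained complexity asks for the exact exponent: how much faster can one check a refutation than run the search oneself?

A basic test case is the \emph{$k$-SUM problem}. We are given $k$ lists of $N$ integers, and ask whether one can pick an entry from each list so that the sum is zero. Its exponential-time counterpart is the \emph{Subset Sum problem}, which asks whether some subset of $n$ given integers adds up to a given target. Meet-in-the-middle solves 4-SUM in time $\tilde O(N^2)$ and Subset Sum in time $2^{n/2}\poly(n)$ \cite{HS74}.\footnote{The notation $\tilde O$ suppresses polylogarithmic factors.} The first bound implies the second, since splitting the $n$ integers into four groups gives a 4-SUM instance with $N\approx 2^{n/4}$ \cite{SS81}.

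\subsection{Fine-grained Merlin--Arthur protocols}

In a \emph{Merlin--Arthur} (MA) protocol, an all-powerful prover Merlin sends one message to a randomized verifier Arthur. Arthur must always accept the honest proof of a true statement, and must reject any proof of a false statement with probability at least $1/2$. The cost is Arthur's running time, including the time to read the proof.

Williams \cite{Wil16} showed that such protocols can be quadratically faster than exhaustive search. For example, the unsatisfiability of a polynomial-size formula on $n$ variables can be certified in time $2^{n/2}\poly(n)$. Bj\"orklund and Kaski \cite{BK16} obtained similar savings for a range of counting problems. Akmal, Chen, Jin, Raj, and Williams \cite{ACJRW22} gave protocols of near-linear time for 3-SUM and for all-pairs shortest paths, and Trabelsi \cite{Tra26} recently gave one of cubic time for all-pairs maximum flow.

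For problems whose standard algorithm is meet-in-the-middle, the savings have been smaller. Nederlof \cite{Ned17} gave an MA refutation of Subset Sum in time $2^{0.49991n}\poly(n)$. The best bounds we know of are those of \cite{ACJRW22}: time $\tilde O(N^{k/3})$ for $k$-SUM, hence $\tilde O(N^{4/3})$ for 4-SUM, and time $2^{n/3}\poly(n)$ for Subset Sum. These bounds leave open whether meet-in-the-middle admits a quadratic speedup as well, that is, whether 4-SUM can be refuted in time about $N$ and Subset Sum in time about $2^{n/4}$.

\subsection{Our results}

We answer this question in the affirmative.

\begin{thm}\label{thm:main}
There is an MA protocol which, given four lists of $N$ integers of $\polylog(N)$ bits each, certifies that they have no 4-SUM solution in time
$$N\cdot 2^{O(\sqrt{\log N\log\log N})}=N^{1+o(1)}.$$
\end{thm}

The exponent $1$ cannot be improved. A change to any single entry can create a solution, so on an honest proof Arthur must read each entry with probability at least $1/2$.

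Theorem \ref{thm:main} gives MA refutations of Subset Sum in time $2^{n/4+o(n)}$ and of $k$-SUM in time $N^{\lceil k/4\rceil+o(1)}$. One ingredient of the proof also applies to quantified Boolean formulas (QBF). For polynomial-size QBFs on $n$ variables, Williams \cite{Wil16} gave a protocol of time $2^{2n/3}\poly(n)$ with an extra round, in which Arthur tosses coins before Merlin speaks. Without that round, \cite{ACJRW22} achieved time $2^{4n/5}\poly(n)$. We obtain time $2^{2n/3}\poly(n)$ without the extra round, and time $2^{n/2+o(n)}$ for formulas with $o(n/\log n)$ quantifier blocks. These results appear in Section \ref{sec:apps}. We do not know whether $2^{n/2+o(n)}$ is possible for all QBFs, or whether the overhead in Theorem \ref{thm:main} can be made polylogarithmic.

Finally, subexponential-time algorithms for 3-SAT were announced in 2026 (see the discussions in \cite{MIT26,HLLO26}). We use no hardness hypothesis, so our proofs are unaffected. We have not examined what those algorithms imply for Subset Sum or QBF. Theorem \ref{thm:main} is essentially optimal in any case.

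\subsection{Proof overview}

We first recall the algebraic method behind the known quadratic speedups and the reason that earlier protocols for 4-SUM stop at $N^{4/3}$. We then describe the idea that we borrow from communication complexity, and how we use it.

\paragraph{Batch evaluation \cite{Wil16,BK16}:} Let $E$ be a polynomial of degree $\Delta$ in a small number of variables, computed by an arithmetic circuit of size $S$. Suppose that Arthur wants its values at points $z_1,\ldots,z_K$. Let $Z(X)$ be a curve of degree less than $K$ through these points. Merlin sends the univariate polynomial $E(Z(X))$, and Arthur tests it at one random point. The cost is roughly $K\Delta+S$ in place of $KS$. This is a relative of the communication protocol of Aaronson and Wigderson \cite{AW09}. It gives a quadratic speedup when $K\approx S$ and the degree is tiny. Meet-in-the-middle does not obviously fit this pattern, because it sorts or hashes its data, and the direct arithmetization of a sorting network has polynomially large degree.

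\paragraph{One large prime \cite{CGIMPS16,ACJRW22}:} Earlier refutations avoid sorting. Merlin names a prime $p$, lists all solutions modulo $p$ so that Arthur can see that they are spurious, and proves that the list is complete by counting the solutions modulo $p$. For 4-SUM the list has about $N^4/p$ entries, and the count can be verified in time about $\sqrt p+N$. The two costs balance at $N^{4/3}$.

\paragraph{Many small primes \cite{Che20,AR23}:} Chen \cite{Che20} shortened the MA communication protocol for inner product by running it modulo many small primes. The point is that a nonzero integer of bounded size vanishes modulo only a few of them. Abboud and Ron-Zewi \cite{AR23} turned this into a method of \emph{alphabet reduction}. Their reduction has an encoding step whose cost is polynomial in the alphabet size. Trading one large prime for many small ones makes this dependence negligible, while sums can still be computed separately modulo each prime.

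\paragraph{This work -- a hash table of low degree:} We apply the same trade to memory addresses. Write the problem as $(A_0+B_0)\cap(A_1+B_1)=\emptyset$. As in the modular form \cite{HJ10} of the Schroeppel--Shamir algorithm \cite{SS81}, an additive hash function splits the $N^2$ sums on each side into about $N$ classes of about $N$ sums. We make the classes the points of a batch evaluation. It remains to test whether the two lists of one class intersect, using a circuit of size $N^{1+o(1)}$ and degree $N^{o(1)}$.

An algorithm would store each sum $v$ at address $v \bmod q$, for a prime $q\approx N$. A shallow circuit that does this directly needs about $q$ wires per item, which is too many. We use the address $(v\bmod q_1,\ldots,v\bmod q_d)$ for $d$ primes of size about $N^{1/d}$, and move each item to its address one residue at a time. This resembles routing with combining on a butterfly network \cite{Ran91}. Each step has constant depth and costs a polynomial in the size of one small prime per item. Distinct sums rarely collide on the way, because their difference has few prime divisors. Items that do collide are discarded. To keep the test sound, the circuit runs a square grid of such tables, and checks that each item of the first list survives in a whole row and each item of the second list survives in a whole column.

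The result is a Boolean circuit of depth $O(d)$ with unbounded fan-in. We replace its gates by the probabilistic polynomials of \cite{BRS91,Tar93,ABFR94}, for a total degree of $(\log N)^{O(d)}$. Probabilistic polynomials have been used in this way when public coins are available before the proof is sent \cite{GR15}. Here there are no such coins, so we let Merlin choose the polynomials and prove that they make no error. This is possible because their errors can be detected gate by gate, a feature also exploited by Braverman \cite{Bra10}. The resulting statement is that certain long integers vanish, and we check it modulo many short primes, again as in \cite{Che20,AR23}. Taking $d\approx\sqrt{\log N/\log\log N}$ balances size against degree.

\paragraph{Paper organization.} Section \ref{sec:prelim} fixes the model and the problems. Section \ref{sec:ma} gives the MA protocol for batches of shallow circuits, and Section \ref{sec:red} reduces 4-SUM to such batches, proving Theorem \ref{thm:main}. Section \ref{sec:apps} treats $k$-SUM, Subset Sum, and QBF.

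\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\ldots,n\}$ and $\Z_q=\Z/q\Z$, and logarithms are in base $2$. For sets or lists of integers, $A+B$ is the set of all sums $a+b$ with $a\in A$ and $b\in B$. For a tuple $i=(i_1,\ldots,i_d)$ we write $i_{>j}=(i_{j+1},\ldots,i_d)$, and we define $i_{<j}$ and $i_{\le j}$ similarly. Running times refer to a random-access machine that can sample uniformly from a given range of integers. Size parameters are assumed to be sufficiently large.

\subsection{Protocols and problems}

\begin{defn}[MA protocol]
An \textsf{MA protocol of time $T$} for a statement about an input $x$ is a randomized algorithm (Arthur) that reads $x$ and a proof (from Merlin) in total time at most $T$, such that:
\begin{itemize}
\item (Completeness) If the statement is true, then some proof is accepted with probability $1$.
\item (Soundness) If the statement is false, then every proof is accepted with probability at most $1/2$.
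\end{itemize}
An \textsf{MA refutation} for a search problem is an MA protocol for the statement that the input has no solution.
\end{defn}

\begin{defn}[$k$-SUM]
The input consists of nonempty lists $L_1,\ldots,L_k$, each of at most $N$ integers of $\polylog(N)$ bits. A \textsf{solution} is a tuple in $L_1\times\cdots\times L_k$ whose sum is zero.
\end{defn}

\begin{defn}[Subset Sum]
The input consists of $n$ integers and a target, all of $\poly(n)$ bits. A \textsf{solution} is a subset of the $n$ integers whose sum equals the target.
\end{defn}

\begin{defn}[QBF]
A \textsf{QBF on $n$ variables} is a sentence $\mathsf Q_1x_1\cdots\mathsf Q_nx_n\,\varphi(x)$, where each $\mathsf Q_i$ is $\exists$ or $\forall$, and $\varphi$ is a formula of size $\poly(n)$ over $\{\wedge,\vee,\neg\}$. A \textsf{block} is a maximal run of equal quantifiers.
\end{defn}

Our \textsf{circuits} have input gates, constants, NOT gates, and AND and OR gates of unbounded fan-in. The \textsf{size} is the number of gates plus the number of wires. The \textsf{depth} of a gate is the largest number of AND and OR gates on a path ending at it, and the depth of a circuit is the largest depth of a gate.

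\begin{defn}[Batch evaluation]
An instance of $\Batch_{K,m,S,D}$ consists of strings $z_1,\ldots,z_K\in\{0,1\}^m$ and a circuit $C:\{0,1\}^m\to\{0,1\}$ of size at most $S$ and depth at most $D$. It is \textsf{valid} if $C(z_i)=1$ for all $i\in[K]$.
\end{defn}

\subsection{Primes and polynomials}

A nonzero integer of absolute value at most $2^t$ has at most $t$ distinct prime divisors. By Chebyshev's bound, the $n$-th prime is $O(n\log n)$, so a sieve lists the first $n$ primes in time $\tilde O(n)$. The field $\F_{2^n}$ can be constructed deterministically in time $\poly(n)$ \cite{Sho90}. We also use fast univariate arithmetic.

\begin{thm}[\cite{GG13}, Chapter 10]\label{thm:fast}
Over any field, each of the following takes $\tilde O(n)$ field operations: evaluating a polynomial of degree at most $n$ at $n$ points, interpolating a polynomial of degree less than $n$ from $n$ values, and multiplying $n$ linear polynomials.
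\end{thm}

\section{MA protocol for batches of shallow circuits}\label{sec:ma}

In this section we extend batch evaluation from polynomials of low degree to Boolean circuits of low depth. Note that the exact degree of such a circuit, as a function of its wires, can be as large as its size.

\begin{thm}[MA protocol for $\Batch$]\label{thm:batch}
Let $S\ge2$, $D\ge1$, and $\lambda=\lceil\log(2KS)\rceil$. The validity of an instance of $\Batch_{K,m,S,D}$ has an MA protocol of time $(Km+S)\cdot\lambda^{O(D)}$.
\end{thm}

By De Morgan's laws we may assume that $C$ has no AND gates, at the price of a constant factor in $S$. Set
$$\tau=6\lambda^2,\qquad \Delta=4\tau^D,\qquad t=4(3\lambda\tau)^D+3\lambda.$$
For an OR gate $g$, let $I_g$ be the set of gates that feed into it. A \textsf{selection} consists of subsets $I_{g,1},\ldots,I_{g,\tau}\subseteq I_g$ for every OR gate $g$. Given a selection, we attach to each gate $g$ an integer polynomial $P_g$ in the $m$ input variables. An input gate gets its variable and a constant gate gets its value. The negation of a gate $h$ gets $1-P_h$. An OR gate $g$ gets
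$$P_g=1-\prod_{s=1}^{\tau}\Big(1-\sum_{h\in I_{g,s}}P_h\Big).$$
With $\mathrm{out}$ denoting the output gate, the \textsf{error polynomial} of the selection is
$$E=(1-P_{\mathrm{out}})^2+\sum_{\text{OR gates }g}\Big((1-P_g)\sum_{h\in I_g}P_h\Big)^2.$$
It can be evaluated with $O(S\tau)$ ring operations.

\begin{claim}\label{clm:error}
$\;$
\begin{enumerate}
\item\label{it:size} For every selection, $\deg E\le\Delta$, and $0\le E(z)\le2^t$ for all $z\in\{0,1\}^m$.
\item\label{it:sound} For every selection and every $z\in\{0,1\}^m$, if $E(z)=0$ then $C(z)=1$.
\item\label{it:complete} If the instance is valid, then some selection has $E(z_i)=0$ for all $i\in[K]$.
\end{enumerate}
\end{claim}

\begin{proof}
For the first item, a gate $g$ of depth $j$ has $\deg P_g\le\tau^j$, so $\deg E\le4\tau^D$. Let $b_j=(3\lambda\tau)^j$. We show by induction that $|P_g(z)|$ and $|1-P_g(z)|$ are at most $2^{b_j}$ for gates of depth at most $j$. This is clear for $j=0$, and it is preserved by negation. For an OR gate of depth $j$, each of the $\tau$ factors has absolute value at most $1+S2^{b_{j-1}}\le2^{\lambda+b_{j-1}}$, and $\tau(\lambda+b_{j-1})+1\le b_j$. This completes the induction, and gives $E(z)\le2^{2b_D}+S^32^{4b_D}\le2^t$.

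For the second item, $E(z)=0$ forces each of the squares to vanish. We show by induction that $P_g(z)$ equals the value $g(z)$ of the gate. Only OR gates need an argument. If all gates in $I_g$ have value $0$, then $P_g(z)=0$ by definition. Otherwise $\sum_{h\in I_g}P_h(z)>0$, and the vanishing of the square for $g$ gives $P_g(z)=1$. Hence $C(z)=P_{\mathrm{out}}(z)=1$.

For the third item, pick a random selection as follows. For each OR gate $g$ and each $j\in[\lambda]$, sample $6\lambda$ independent subsets of $I_g$, keeping each element with probability $2^{-j}$. Fix $g$ and $z_i$ such that $k\ge1$ gates of $I_g$ have value $1$ on $z_i$, and take $j\in[\lambda]$ with $2^{j-1}\le k<2^j$. A subset sampled at rate $2^{-j}$ contains exactly one of these $k$ gates with probability
$$k2^{-j}(1-2^{-j})^{k-1}\ge\frac1{2e}>\frac16.$$
So the probability that no subset has this property is at most $(5/6)^{6\lambda}\le e^{-\lambda}<1/(KS)$. By a union bound, some selection has such a subset for all these pairs $(g,z_i)$ at once. That subset makes a factor in the definition of $P_g$ vanish, so induction gives $P_g(z_i)=g(z_i)$ for all $g$ and $i$. Since $C(z_i)=1$, all the squares in $E(z_i)$ vanish.
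\end{proof}

Let $p_1,\ldots,p_{10t}$ be the first $10t$ primes larger than $10K\Delta$. For $\ell\in[10t]$, let $Z_\ell$ be the $m$-tuple of polynomials in $\F_{p_\ell}[X]$ of degree less than $K$ with $Z_\ell(i)=z_i$ for all $i\in[K]$.

\paragraph{The protocol:}
\begin{enumerate}
\item Merlin sends a selection. It determines $E$, and hence the polynomials $F_\ell(X)=E(Z_\ell(X))\in\F_{p_\ell}[X]$, which have degree less than $K\Delta$.
\item For each $\ell\in[10t]$, Merlin sends the coefficients of a polynomial $\tilde F_\ell\in\F_{p_\ell}[X]$ of degree less than $K\Delta$, which he claims is $F_\ell$.
\item Arthur samples $\ell\in[10t]$ and $x\in\F_{p_\ell}$ uniformly.
\item Arthur accepts if and only if $\tilde F_\ell(i)=0$ for all $i\in[K]$, and $\tilde F_\ell(x)=E(Z_\ell(x))$.
\end{enumerate}

\paragraph{Completeness:} For a valid instance, Merlin sends the selection from Item \ref{it:complete} of Claim \ref{clm:error}, together with $\tilde F_\ell=F_\ell$. Then $\tilde F_\ell(i)=E(z_i)\bmod p_\ell=0$ for all $i$, and both tests always pass.

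\paragraph{Soundness:} Suppose that $C(z_i)=0$ for some $i$, and fix any proof. By Items \ref{it:size} and \ref{it:sound} of Claim \ref{clm:error}, $E(z_i)$ is a nonzero integer of size at most $2^t$. So $p_\ell$ divides it with probability at most $0.1$. If $p_\ell$ does not divide it, then $F_\ell(i)\ne0$, and the first test can pass only if $\tilde F_\ell\ne F_\ell$. In that case the second test passes with probability at most $K\Delta/p_\ell\le0.1$. Arthur therefore accepts with probability at most $0.2$.

\paragraph{Running time:} The quantities $\tau$, $\Delta$, $t$, and $\log p_\ell$ are all at most $\lambda^{O(D)}$. The selection takes $O(S\tau)$ bits, and the polynomials have $10tK\Delta$ coefficients in total. Arthur finds the primes in time $\tilde O(K\Delta+t)$. By Theorem \ref{thm:fast}, he evaluates $\tilde F_\ell$ with $\tilde O(K\Delta)$ field operations and computes $Z_\ell(x)$ with $m\cdot\tilde O(K)$ more. Evaluating $E$ takes another $O(S\tau)$. This proves Theorem \ref{thm:batch}.

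\section{From 4-SUM to batch evaluation}\label{sec:red}

In this section we reduce the refutation of 4-SUM to a few batches of shallow circuits. Throughout, let
$$\Lambda=2^{\sqrt{\log N\log\log N}},\qquad d=\Big\lceil\sqrt{\log N/\log\log N}\Big\rceil,$$
so that $N^{1/d}\le\Lambda$ and $(\log N)^d\le\Lambda^{O(1)}$.

\begin{lem}[From 4-SUM to $\Batch$]\label{lem:red}
There is a deterministic algorithm of time $N\Lambda^{O(1)}$ that takes a 4-SUM instance and an advice string of $\polylog(N)$ bits. It either rejects, or outputs $O(\log N)$ instances of $\Batch$, each with $K,S\le N\Lambda^{O(1)}$, $m\le\Lambda^{O(1)}$, and $D=O(d)$. Moreover:
\begin{itemize}
\item If the 4-SUM instance has no solution, then for some advice the algorithm does not reject and all of its outputs are valid.
\item If the 4-SUM instance has a solution, then for every advice the algorithm rejects or one of its outputs is not valid.
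\end{itemize}
\end{lem}

Theorem \ref{thm:main} follows at once. Merlin sends the advice, together with a proof from Theorem \ref{thm:batch} for each output. Arthur accepts if the algorithm does not reject and all these proofs are accepted. The total time is $N\Lambda^{O(1)}(\log N)^{O(d)}=N\Lambda^{O(1)}$.

To prove the lemma we need some notation and a routing circuit. Let $U\ge1$ bound the absolute values of the input integers, and set
$$w=\lceil N^{1/d}\rceil,\qquad R=\lceil2\log N\rceil,\qquad\beta=\lceil\log(4U)\rceil.$$
Let $\calP$ be the set of the first $8R\beta w$ primes, and let $Q$ be the largest of them. Then $w\le Q\le w\cdot\polylog(N)$, so
\begin{equation}\label{eq:sizes}
Q\le\Lambda^{O(1)}\qquad\text{and}\qquad N\le w^d\le Q^d\le N\Lambda^{O(1)}.
\end{equation}
A \textsf{value} is an integer in $[-2U,2U]$. The difference of two distinct values $v,v'$ has at most $\beta$ prime divisors, so
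\begin{equation}\label{eq:collision}
\Pr_{q\in\calP}\,[\,v\equiv v'\pmod q\,]\le\frac1{8Rw}.
\end{equation}
For a tuple $\bq=(q_1,\ldots,q_d)\in\calP^d$, with repetitions allowed, define
$$G_\bq=\Z_{q_1}\times\cdots\times\Z_{q_d},\qquad h_\bq(v)=(v\bmod q_1,\ldots,v\bmod q_d).$$
The map $h_\bq:\Z\to G_\bq$ is a group homomorphism.

Our circuits store values by their residues. The string $\word(v)$ has one bit for each pair $(q,y)$ with $q\in\calP$ and $y\in\Z_q$, and this bit is $1$ exactly when $v\equiv y\pmod q$. By \eqref{eq:collision}, distinct values give distinct strings. A \textsf{word} is either $\word(v)$ for a value $v$, or the all-zero string, which we call \textsf{blank}. A word $x$ has at most $Q^2$ bits, and we write $x\langle q,y\rangle$ for its $(q,y)$-bit. We use three operations on words.
\begin{itemize}
\item Adding a fixed integer $a$ sends $\word(v)$ to $\word(a+v)$ and blank to blank. It is a permutation of the bits.
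\item Testing whether a word is blank, or whether two words are equal, takes constant depth and size $\poly(Q)$.
\item The $\merge$ of $w$ words is $\word(v)$ if at least one of them is $\word(v)$ and all the others are $\word(v)$ or blank. In every other case it is blank. To compute it, take the bitwise OR, and erase the result if it has two $1$'s belonging to the same prime. This also takes constant depth and size $\poly(Q)$.
\end{itemize}

The next lemma builds a hash table from an array of words, and reports which entries made it into the table.

\begin{lem}[Routing Lemma]\label{lem:route}
For each $\bq\in\calP^d$ there is a circuit of depth $O(d)$ and size $N\Lambda^{O(1)}$, constructible in time $N\Lambda^{O(1)}$, with the following behavior. Its input is an array of words $(X[i])_{i\in[w]^d}$. Its output is an array of words $(V[y])_{y\in G_\bq}$ and one flag for each $i\in[w]^d$. Say that $i$ \textsf{survives} if its flag is $1$. Then:
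\begin{enumerate}
\item\label{it:origin} Every non-blank word in $V$ occurs in $X$.
\item\label{it:arrive} If $X[i]=\word(v)$ and $i$ survives, then $V[h_\bq(v)]=\word(v)$.
\item\label{it:prob} For every fixed $X$ and every $i$ with $X[i]$ non-blank, the probability over a uniform $\bq\in\calP^d$ that $i$ does not survive is at most $1/(4R)$.
\end{enumerate}
\end{lem}

\begin{proof}
The circuit has levels $j=0,\ldots,d$. The cells of level $j$ are the tuples $(y_{\le j},i_{>j})\in\Z_{q_1}\times\cdots\times\Z_{q_j}\times[w]^{d-j}$, and each cell $c$ holds a word $V_j[c]$. Set $V_0=X$. For $j\ge1$, the \emph{predecessors} of the cell $(y_{\le j},i_{>j})$ are the $w$ cells $(y_{<j},i_j,i_{>j})$ of level $j-1$, where $i_j$ ranges over $[w]$. Set
$$V_j[y_{\le j},i_{>j}]=\merge\Big(V_{j-1}[c]\langle q_j,y_j\rangle\cdot V_{j-1}[c]\ :\ c\text{ is a predecessor}\Big).$$
That is, a cell merges those words of its predecessors whose values are congruent to $y_j$ modulo $q_j$. The output array is $V=V_d$.

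The flags are computed in the opposite direction. Let $f_d[y]=1$ exactly when $V_d[y]$ is non-blank. For a cell $c=(y_{<j},i_j,i_{>j})$ of level $j-1$, let
$$f_{j-1}[c]=\bigvee_{y_j\in\Z_{q_j}}\Big(V_{j-1}[c]\langle q_j,y_j\rangle\wedge f_j[y_{\le j},i_{>j}]\Big).$$
The flag of $i$ is $f_0[i]$. Note that on every level, a cell with flag $1$ holds a non-blank word. Each level has at most $Q^d$ cells, and each cell takes constant depth and size $\poly(Q)$ in each direction. The bounds on depth, size, and construction time follow from \eqref{eq:sizes}.

Induction on $j$ gives the following property, whose case $j=d$ implies Item \ref{it:origin}.
\begin{quote}
$(*)$ If $\word(v')$ is an argument of the merge at the cell $(y_{\le j},i_{>j})$, then $h_\bq(v')_{\le j}=y_{\le j}$, and $X[i']=\word(v')$ for some $i'$ with $i'_{>j}=i_{>j}$.
\end{quote}

Now let $X[i]=\word(v)$, and consider the path of cells $c_j=(h_\bq(v)_{\le j},i_{>j})$, which leads from $c_0=i$ to $c_d=h_\bq(v)$. By the definitions:
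\begin{quote}
$(**)$ If $V_{j-1}[c_{j-1}]=\word(v)$, then $\word(v)$ is an argument of the merge at $c_j$, and $f_{j-1}[c_{j-1}]=f_j[c_j]$.
\end{quote}

For Item \ref{it:arrive}, suppose that $c_{j-1}$ holds $\word(v)$ and has flag $1$. By $(**)$, $c_j$ has flag $1$, so it holds a non-blank word. Since $\word(v)$ is an argument of its merge, that word is $\word(v)$. Induction along the path gives $V[h_\bq(v)]=\word(v)$.

For Item \ref{it:prob}, call $j\in[d]$ \emph{bad} if there is an $i'$ with $i'_{>j}=i_{>j}$ and $X[i']=\word(v')$, where $v'\ne v$ and $h_\bq(v')_{\le j}=h_\bq(v)_{\le j}$. There are $w^j$ candidates for $i'$, and the primes $q_1,\ldots,q_j$ are independent. By \eqref{eq:collision}, the probability that some $j$ is bad is at most
$$\sum_{j=1}^d w^j(8Rw)^{-j}\le\frac1{4R}.$$
Suppose that no $j$ is bad. By $(*)$, every non-blank argument of the merge at $c_j$ equals $\word(v)$. By $(**)$ and induction, every cell on the path holds $\word(v)$, and all these cells have the same flag. The last one has flag $1$, so $i$ survives.
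\end{proof}

\paragraph{The reduction:}
Let $A_0=L_1$, $B_0=L_2$, $A_1=-L_3$, and $B_1=-L_4$. The instance has no solution if and only if $A_0+B_0$ and $A_1+B_1$ are disjoint. For each side $\sigma\in\{0,1\}$, remove the duplicates from $B_\sigma$, and repeat entries of $A_\sigma$ so that it becomes an array $(a_{\sigma,i})_{i\in[w]^d}$. Say that $\bp\in\calP^d$ \textsf{isolates} an element $b$ of $B_\sigma$ if no other element of $B_\sigma$ has the same image under $h_\bp$.

The advice consists of $R$ \emph{outer} tuples in $\calP^d$, and a grid of $R^2$ \emph{inner} tuples $\bq^{r,s}\in\calP^d$, where $r,s\in[R]$. The algorithm rejects unless each element of $B_0$ and each element of $B_1$ is isolated by more than $R/2$ of the outer tuples.

Fix an outer tuple $\bp=(p_1,\ldots,p_d)$. For $y\in G_\bp$, let $T_\sigma[y]=\word(b)$ if some $b\in B_\sigma$ is isolated by $\bp$ and has $h_\bp(b)=y$. Let $T_\sigma[y]$ be blank otherwise. For $z\in G_\bp$, define arrays of words
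$$X^{\bp,z}_\sigma[i]=a_{\sigma,i}+T_\sigma[z-h_\bp(a_{\sigma,i})],\qquad i\in[w]^d.$$
The non-blank entries of $X^{\bp,z}_\sigma$ are exactly the words of the sums $a+b$ such that $a\in A_\sigma$, $b\in B_\sigma$ is isolated by $\bp$, and $h_\bp(a+b)=z$.

We build a circuit $C_\bp$ whose input is an element $z\in G_\bp$, given by the indicator bits $[z_j=c]$ for $j\in[d]$ and $c\in\Z_{p_j}$. It works in three steps.
\begin{enumerate}
\item\label{step:shift} It computes the two arrays $X^{\bp,z}_\sigma$. Let $e_j$ be the $j$-th unit vector of $G_\bp$. Starting from the constants $T^{(0)}_\sigma=T_\sigma$, it computes bitwise
$$T^{(j)}_\sigma[y]=\bigvee_{c\in\Z_{p_j}}\Big([z_j=c]\wedge T^{(j-1)}_\sigma[y+ce_j]\Big),\qquad j\in[d],\ y\in G_\bp.$$
Then $T^{(d)}_\sigma[y]=T_\sigma[y+z]$, so $X^{\bp,z}_\sigma[i]$ is a fixed permutation of the bits of $T^{(d)}_\sigma[-h_\bp(a_{\sigma,i})]$.
\item\label{step:route} For each $\sigma$ and each $(r,s)$, it applies the circuit of Lemma \ref{lem:route} for $\bq^{r,s}$ to $X^{\bp,z}_\sigma$. This gives a table $V^{r,s}_\sigma$, and flags that tell which indices of side $\sigma$ survive at $(r,s)$.
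\item\label{step:test} It outputs $1$ if and only if the following three conditions hold:
\begin{enumerate}
\item[(a)] For every $i$ with $X^{\bp,z}_0[i]$ non-blank, there is an $r$ such that $i$ survives on side $0$ at $(r,s)$ for all $s$.
\item[(b)] For every $i$ with $X^{\bp,z}_1[i]$ non-blank, there is an $s$ such that $i$ survives on side $1$ at $(r,s)$ for all $r$.
\item[(c)] There are no $r,s,y$ for which $V^{r,s}_0[y]$ and $V^{r,s}_1[y]$ are equal and non-blank.
\end{enumerate}
\end{enumerate}
For each outer tuple $\bp$, the algorithm outputs the $\Batch$ instance that consists of $C_\bp$ and all the inputs $z\in G_\bp$.

\paragraph{Correctness:}
The two items of Lemma \ref{lem:red} are restated in the following claim.

\begin{claim}
$\;$
\begin{itemize}
\item If $A_0+B_0$ and $A_1+B_1$ are disjoint, then some advice is not rejected and gives $C_\bp(z)=1$ for all outer tuples $\bp$ and all $z\in G_\bp$.
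\item If $A_0+B_0$ and $A_1+B_1$ intersect, then every advice that is not rejected gives $C_\bp(z)=0$ for some outer tuple $\bp$ and some $z\in G_\bp$.
\end{itemize}
\end{claim}

\begin{proof}
For the first item, choose all tuples independently and uniformly. By \eqref{eq:sizes} and \eqref{eq:collision}, an outer tuple fails to isolate a given $b\in B_\sigma$ with probability at most $N(8Rw)^{-d}\le1/16$. So at least $R/2$ of the outer tuples fail with probability at most $2^R16^{-R/2}=2^{-R}\le N^{-2}$. Hence the advice is rejected with probability at most $2/N$. Fix outer tuples for which it is not rejected.

The arrays $X^{\bp,z}_\sigma$ are now fixed, and they do not depend on the inner tuples. Consider a non-blank entry on side $0$. By Item \ref{it:prob} of Lemma \ref{lem:route}, it fails to survive somewhere in a given row of the grid with probability at most $1/4$. The rows are independent, so the entry violates (a) with probability at most $4^{-R}\le N^{-4}$. The same argument with columns applies to side $1$ and (b). All the arrays together have at most $2RQ^dw^d\le N^3$ entries. So some choice of inner tuples satisfies (a) and (b) for all $\bp$ and $z$. Condition (c) holds for every choice, since by Item \ref{it:origin} of Lemma \ref{lem:route} the table $V_\sigma^{r,s}$ holds only values from $A_\sigma+B_\sigma$.

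For the second item, let $v=a_{0,i}+b_0=a_{1,i'}+b_1$, where $b_0\in B_0$ and $b_1\in B_1$. Each of $b_0$ and $b_1$ is isolated by more than half of the outer tuples, so some outer tuple $\bp$ isolates both. For $z=h_\bp(v)$ we get
$$X^{\bp,z}_0[i]=X^{\bp,z}_1[i']=\word(v).$$
If (a) or (b) fails on this input, we are done. Otherwise, let $r$ be the row given by (a) for $i$, and let $s$ be the column given by (b) for $i'$. Both indices survive at $(r,s)$. By Item \ref{it:arrive} of Lemma \ref{lem:route}, the tables $V^{r,s}_0$ and $V^{r,s}_1$ both hold $\word(v)$ at the address $h_{\bq^{r,s}}(v)$. So (c) fails.
\end{proof}

\paragraph{Running time:}
The advice has $(R+R^2)\,d\,\lceil\log Q\rceil=\polylog(N)$ bits. The isolation tests and the tables $T_\sigma$ take time $N\Lambda^{O(1)}$. Step \ref{step:shift} has depth $2d$ and size $dQ^d\poly(Q)$. Step \ref{step:route} consists of $2R^2$ routing circuits in parallel. Step \ref{step:test} has constant depth and size $R^2Q^d\poly(Q)$. By \eqref{eq:sizes}, the circuit $C_\bp$ has depth $O(d)$ and size $N\Lambda^{O(1)}$, and it can be written down within the same time bound. Finally, $K=|G_\bp|\le Q^d$ and $m\le dQ$. This proves Lemma \ref{lem:red}, and with it Theorem \ref{thm:main}.

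\section{Applications}\label{sec:apps}

We first derive two consequences of Theorem \ref{thm:main}, and then turn to quantified formulas.

\paragraph{$k$-SUM.}

\begin{cor}[MA refutation of $k$-SUM]
For every fixed $k\ge4$, $k$-SUM has an MA refutation of time $N^{\lceil k/4\rceil+o(1)}$.
\end{cor}

\begin{proof}
Divide the lists into four nonempty groups of at most $\lceil k/4\rceil$ lists. For each group, list all sums that take one entry from each of its lists. Apply Theorem \ref{thm:main} to the four resulting lists.
\end{proof}

This improves on the $\tilde O(N^{k/3})$ bound of \cite{ACJRW22} for $k\in\{4,7,8\}$ and for all $k\ge10$.

\paragraph{Subset Sum.}

\begin{cor}[MA refutation of Subset Sum]
Subset Sum on $n$ integers has an MA refutation of time $2^{n/4+O(\sqrt{n\log n})}$.
\end{cor}

\begin{proof}
Divide the integers into four groups of size at most $\lceil n/4\rceil$, list the subset sums of each group, and subtract the target from every entry of the first list. This is an equivalent 4-SUM instance with $N=2^{\lceil n/4\rceil}$, and its entries have $\poly(n)=\polylog(N)$ bits. Apply Theorem \ref{thm:main}.
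\end{proof}

\paragraph{QBF with few alternations.}

In both results on QBF we split the variables into the first $k$ \emph{outer} variables and the last $n-k$ \emph{inner} variables. Merlin sends a table $g:\{0,1\}^k\to\{0,1\}$, and claims that $g(u)$ is the truth value of the sentence that remains when the outer variables are set to $u$. Arthur evaluates the outer quantifiers on $g$ in time $2^k\poly(n)$, and rejects if the result is false. It remains to verify that the table is correct.

\begin{cor}[MA protocol for QBF with few blocks]
The truth of a QBF with $n$ variables and $b$ blocks has an MA protocol of time $2^{n/2+O(\sqrt n+b\log n)}$.
\end{cor}

\begin{proof}
Let $k=\lceil n/2\rceil$. The formula $\varphi$ can be rebalanced in polynomial time to fan-in $2$ and depth $O(\log n)$ \cite{Spi71}. Cut it into $O(1)$ layers of depth $\lfloor\frac12\log n\rfloor$. Each piece depends on at most $\sqrt n$ bits, so writing the pieces as DNFs gives a circuit for $\varphi$ of constant depth and size $2^{O(\sqrt n)}$. Take one copy of it for each assignment to the inner variables, and add one layer of AND or OR gates for each block of inner quantifiers. Comparing the result with one more input bit gives a circuit of depth $b+O(1)$ and size $2^{n/2+O(\sqrt n)}$, which accepts $(u,g(u))$ exactly when $g(u)$ is correct. Apply Theorem \ref{thm:batch} to these $2^k$ inputs.
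\end{proof}

By an observation of \cite{ACJRW22}, no algebrizing protocol improves on the exponent $n/2$, even for a single universal block.

\paragraph{General QBF.}

With many alternations, we keep the plan of Section \ref{sec:ma}: Merlin chooses an arithmetization and proves that it is correct at every gate. The degree bound below is the one behind the three-round protocol of \cite{Wil16}. We need cheap zero tests, so we work in characteristic $2$, where sums of squares no longer detect errors. We replace them with a sum of rational functions whose poles cannot cancel. Division by a vanishing polynomial is standard in PCPs \cite{BS08}, and sums of fractions are used in lookup arguments \cite{Hab22}.

\begin{thm}[MA protocol for QBF]
The truth of a QBF on $n$ variables has an MA protocol of time $2^{2n/3}\poly(n)$.
\end{thm}

\begin{proof}
Let $\ell=\lceil2n/3\rceil$ and $k=n-\ell$. For the purpose of verifying $g$, we may negate both $g$ and the inner sentence. So assume that at most $\ell/2$ of the inner quantifiers are universal. View the binary strings $\nu$ of length at most $\ell$ as the nodes of a binary tree. Let $\val_\nu(u)$ be the truth value of the sentence that remains when the outer variables are set to $u$ and the first $|\nu|$ inner variables are set to $\nu$. We must check that $g=\val_{\mathrm{root}}$.

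\medskip\noindent\emph{The polynomials.}
Let $\K=\F_{2^{k+2}}$. Merlin sends an element $\rho_\nu\in\K$ for each existential node $\nu$. These elements define polynomials $Y_\nu\in\K[u_1,\ldots,u_k]$. At a leaf, $Y_\nu$ is the gate-by-gate arithmetization of $\varphi(u,\nu)$ over $\F_2$, which has degree $\poly(n)$. At an internal node,
$$Y_\nu=Y_{\nu0}\cdot Y_{\nu1}\quad\text{if $\nu$ is universal},\qquad Y_\nu=Y_{\nu0}+\rho_\nu Y_{\nu1}\quad\text{if $\nu$ is existential}.$$
All these polynomials have degree at most $2^{\ell/2}\poly(n)$. Expand $Y_\nu$ in a fixed $\F_2$-basis of $\K$, with coordinates $Y_{\nu,1},\ldots,Y_{\nu,k+2}\in\F_2[u_1,\ldots,u_k]$, and set
$$P_\nu=1-\prod_{i=1}^{k+2}(1-Y_{\nu,i}).$$
For $u\in\{0,1\}^k$, the bit $P_\nu(u)$ tells whether $Y_\nu(u)\ne0$. For an internal node $\nu$, let $E_\nu=P_\nu-P_{\nu0}P_{\nu1}$ if $\nu$ is universal, and let $E_\nu=P_\nu-1+(1-P_{\nu0})(1-P_{\nu1})$ if $\nu$ is existential.

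At the leaves, $P_\nu$ agrees with $\val_\nu$ on $\{0,1\}^k$. So if every $E_\nu$ vanishes on $\{0,1\}^k$, then $P_{\mathrm{root}}$ agrees with $\val_{\mathrm{root}}$. Conversely, an honest Merlin can make every $E_\nu$ vanish. Working upward from the leaves, he picks $\rho_\nu$ to be nonzero and different from the at most $2^k$ ratios $Y_{\nu0}(u)/Y_{\nu1}(u)$ with $u\in\{0,1\}^k$ and $Y_{\nu1}(u)\neq0$. Then $Y_\nu(u)\ne0$ exactly when $\val_\nu(u)=1$.

Let $\F=\F_{2^{3n}}$, and let $W=\{\alpha_u:u\in\{0,1\}^k\}$ be a $k$-dimensional $\F_2$-subspace of $\F$. Interpolate polynomials $Z=(Z_1,\ldots,Z_k)$ and $G$ of degree less than $2^k$ with $Z(\alpha_u)=u$ and $G(\alpha_u)=g(u)$. Let $e_1,\ldots,e_{2^\ell}\in\F[X]$ be the $2^\ell-1$ polynomials $E_\nu(Z(X))$ together with $P_{\mathrm{root}}(Z(X))-G(X)$. Their degrees are at most
$$\Delta=2^{k+\ell/2}\poly(n)\le2^{2n/3}\poly(n).$$
If all $e_j$ vanish on $W$, then $g$ is correct. If $g$ is correct and Merlin is honest, then they all vanish on $W$.

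\medskip\noindent\emph{The test.}
Let $M(X)=\prod_{\alpha\in W}(X-\alpha)$, fix elements $\gamma_1,\ldots,\gamma_{2^\ell}$ in distinct cosets of $W$, and define the rational function
$$H(X)=\sum_{j=1}^{2^\ell}\frac{e_j(X+\gamma_j)}{M(X+\gamma_j)}.$$
Merlin sends a polynomial $\tilde H$ of degree at most $\Delta$. Arthur picks a uniform $x\in\F$. He accepts if some denominator vanishes at $x$, and otherwise he accepts if and only if $\tilde H(x)=H(x)$.

If all $e_j$ vanish on $W$, then $H$ is a polynomial of degree at most $\Delta$, and $\tilde H=H$ is always accepted. If some $e_j$ does not vanish on $W$, then the $j$-th term has a pole in $W+\gamma_j$, and no other term has a pole there. Hence $(H-\tilde H)\prod_jM(X+\gamma_j)$ is a nonzero polynomial, of degree at most $\Delta+2^n$. The denominators have $2^n$ roots in total, so Arthur accepts with probability at most $(\Delta+2^{n+1})/2^{3n}\le1/2$.

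\medskip\noindent\emph{The running time.}
The proof has length $(2^k+2^\ell+\Delta)\poly(n)$. By Theorem \ref{thm:fast}, Arthur evaluates $Z$, $G$, and $M$ at all the points $x+\gamma_j$ in time $2^\ell\poly(n)$. To evaluate $E_\nu$ or $P_\nu$ at a point of $\F^k$, he computes the coordinate polynomials upward through the subtree of $\nu$. Multiplication in $\K$ is a fixed bilinear map on coordinates, so this takes $\poly(n)$ operations in $\F$ per node, and $2^{\ell-|\nu|}\poly(n)$ in all. Each $\nu$ is evaluated at a different point, but these costs sum to only $2^\ell\poly(n)$ on each of the $\ell$ levels of the tree. The total time is $2^{2n/3}\poly(n)$.
\end{proof}

\end{document}
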